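\documentclass[a4paper]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathsf P}
\newcommand{\DD}{\mathsf D}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bo}{\mathbf o}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{Faster Bounded-Difference Min-Plus Product for Thin Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known running time for the min-plus product of bounded-difference matrices is the geometric mean of the naive time and the time for ordinary matrix multiplication. For an $n\times n^\beta$ matrix and an $n^\beta\times n$ matrix with $\beta\le 1/2$, this is $n^{2+\beta/2+o(1)}$. For every fixed $0<\beta<1/2$ we give a Las Vegas algorithm with expected time $O(n^{2+\beta/2-\eps})$, where $\eps=\eps(\beta)>0$. The same bound holds when either of the other two dimensions is the short one. The main step shows that, for any fixed $\kappa>0$, any $n^{2-\kappa}$ prescribed entries of an ordinary product of this shape can be computed in truly subquadratic time. This was known for $\beta<0.1204$ [Alman \& Vassilevska Williams 26] and then up to $0.172$ [Majdoddin 26]. We do not improve the exponent $(3+\omega)/2$ for square matrices.
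\end{abstract}

\section{Introduction}

For an $n_1\times n_2$ matrix $A$ and an $n_2\times n_3$ matrix $B$, the min-plus product $C=A\star B$ has entries $C_{i,j}=\min_k\{A_{i,k}+B_{k,j}\}$. Its square case is equivalent to all-pairs shortest paths (APSP). Alman and Vassilevska Williams~\cite{AV} recently gave the first truly subcubic algorithm for it, with an exponent very close to $3$. Much better bounds hold for structured inputs, such as matrices with small entries~\cite{AGM} and the following class.

\begin{definition}
An integer matrix is \emph{$\delta$-bounded-difference} if horizontally or vertically adjacent entries differ by at most $\delta$. It is \emph{bounded-difference} if this holds for a fixed integer $\delta$.
\end{definition}

Bringmann, Grandoni, Saha and Vassilevska Williams~\cite{BGSV} computed the min-plus product of two $n\times n$ bounded-difference matrices in time $O(n^{2.825})$, and applied this to language edit distance and RNA folding. Chi, Duan and Xie~\cite{CDX} lowered the time to $\tilde O(n^{2+\omega/3})$, or $\tilde O(n^{2.779})$ with rectangular multiplication. Chi, Duan, Xie and Zhang~\cite{CDXZ} then reached $n^{(3+\omega)/2+o(1)}$, even for monotone matrices. Their method was extended to rectangular matrices by D\"urr~\cite{Durr} and derandomized by Jin, Park, Saha and Xu~\cite{JPSX}. For bounded-difference matrices of shape $n\times n^\beta\times n$ it takes time
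\begin{equation}\label{eq:mid}
n^{(2+\beta+\omega(1,\beta,1))/2+o(1)},
\end{equation}
where $\omega(1,\beta,1)$ is the exponent of the ordinary product of that shape. It is now known that $\omega\le 9/4$~\cite{OpenAI} and that $\omega(1,\beta,1)=2$ for $\beta\le1/2$~\cite{Uzn}. So~\eqref{eq:mid} gives $n^{21/8+o(1)}$ for square matrices and $n^{2+\beta/2+o(1)}$ for $\beta\le1/2$.

\subsection{Our Result}

We work on a word RAM with $O(\log n)$-bit words. All input integers have absolute value $n^{O(1)}$, and logarithms are to base $2$.

\begin{theorem}\label{thm:main}
For every $0<\beta<1/2$ there are $\eps>0$ and a Las Vegas algorithm with the following property. If two of $n_1,n_2,n_3$ are at most $n$ and the third is at most $n^\beta$, it computes the min-plus product of bounded-difference matrices of sizes $n_1\times n_2$ and $n_2\times n_3$ in expected time $O(n^{2+\beta/2-\eps})$.
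\end{theorem}

The proof uses bounded differences only along the inner index. To our knowledge, this is the first polynomial improvement on~\eqref{eq:mid} for any shape. It rests on a theorem about ordinary products.

\begin{theorem}\label{thm:sparse}
For all $0<\beta<1/2$ and $0<\kappa\le1$ there is $\eps>0$ such that both of the following tasks on integer matrices take deterministic time $O(n^{2-\eps})$.
\begin{enumerate}
\item[(a)] Given $X$ of size $n\times n^\beta$, $Y$ of size $n^\beta\times n$, and a set $W$ of at most $n^{2-\kappa}$ positions, compute $(XY)_{i,j}$ for all $(i,j)\in W$.
\item[(b)] Given $V$ of size $n\times n$, as a list of at most $n^{2-\kappa}$ nonzero entries, and $Y$ of size $n\times n^\beta$, compute $VY$.
\end{enumerate}
\end{theorem}

Part (a) was proved for $\beta<0.1204$ in~\cite{AV}, where it is the source of the new algorithms for APSP and 3SUM. Majdoddin~\cite{Maj} extended the range to $0.172$. Theorem~\ref{thm:sparse} covers the whole range in which $\omega(1,\beta,1)=2$ is known, except for its endpoint.

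\paragraph{What is not proved.}
The statement one would most want is an exponent below $(3+\omega)/2$ for square matrices, which are the setting of~\cite{CDX}. We do not obtain it. Cutting a square product into thin ones gives only an exponent near $11/4$. Our saving comes from a step (Lemma~\ref{lem:identity}) that enlarges an inner dimension, and this is free only for thin products. The constants $\eps$ above are very small, and we do not compute them.

\subsection{Overview of our algorithms}

\paragraph{The basic algorithm.}
Following~\cite{CDXZ}, we reduce to counting the solutions of $A_{i,k}+B_{k,j}=H_{i,j}$ for a given matrix $H$. We count the solutions modulo a random number $q$ by algebra, and list the false ones using bounded differences. The two steps cost about $qn^2$ and $n^{2+\beta}/q$. The first step computes $q$ counts for each pair $(i,j)$, although only one is needed. We take $q=pg$ and group the pairs by $H_{i,j}\bmod g$. Each group asks for a sparse set of entries of a thin product, so Theorem~\ref{thm:sparse} lowers the cost to $qn^{2-\eps}$.

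\paragraph{The improved algorithm for sparse products.}
The algorithm of~\cite{AV} skips those multiplications of a recursive algorithm that no wanted entry uses. This works because Sch\"onhage's identity~\cite{Sch} is sparse. The constructions behind $\omega(1,1/2,1)=2$ use interpolation and Fourier transforms, which are dense.

We recover sparsity from matrix non-rigidity. The linear map from products to outputs will be a sparse matrix plus a matrix of low rank, and the low-rank part will be computed with few multiplications. Non-rigidity saves only a tiny power of the dimension, and the saving depends on the algorithm. We therefore cannot start from an arbitrary algorithm of exponent $2+\eta$. Instead we allow only steps that preserve the number of outputs up to a subexponential factor. A separation argument shows that finitely many such steps reach every $\beta<1/2$.

\subsection{Related work}

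Grouping the outputs by a residue comes from reductions to sparse triangle problems~\cite{VX}. It is combined with thin products in~\cite{AV} and by Saha and Ye~\cite{SY}. Section~\ref{sec:basic} is a direct combination of that idea with~\cite{CDXZ}; the new work is in Section~\ref{sec:sparse}. Fischer~\cite{Fis} relates monotone and one-directional bounded-difference min-plus product to general APSP.

The splittings of polynomial products and the separation of a shared leg are due to OpenAI~\cite{OpenAI}. We use them in the form given by Uzna\'nski~\cite{Uzn}, and Lemma~\ref{lem:four} is a first-order analogue of the growth arguments in those papers. Passing to a monotone functional follows the idea of Strassen's asymptotic spectrum~\cite{Str}. Non-rigidity was proved for Hadamard matrices by Alman and Williams~\cite{AW}, for Kronecker powers by Alman~\cite{Alm} and Kivva~\cite{Kiv}, and for Fourier matrices by Dvir and Liu~\cite{DL}.

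\subsection{Structure of our paper}

Section~\ref{sec:basic} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:sparse}. Section~\ref{sec:sparse} proves Theorem~\ref{thm:sparse} and can be read independently.

\section{Basic algorithm}\label{sec:basic}

Subtract from each row of $A$ its first entry, and from each column of $B$ its first entry. This changes $C$ in a known way and makes all entries $O(n)$. For an integer matrix $H$ with entries $O(n)$, write
\[
f_{i,j}(k)=A_{i,k}+B_{k,j}-H_{i,j}.
\]
The \emph{counting problem} asks, for every $(i,j)$, for the number of zeros of $f_{i,j}$. We assume only that $A$ and $B$ change by at most $\delta$ when $k$ changes by one.

\begin{lemma}\label{lem:scale}
The min-plus product reduces, in time $\tilde O(n^2)$, to $O(\log n)$ counting problems with the same $\delta$ and no larger dimensions.
\end{lemma}
\begin{proof}
The case $n_2=1$ is trivial. Otherwise let $A'_{i,k}=\lfloor A_{i,2k-1}/2\rfloor$ and $B'_{k,j}=\lfloor B_{2k-1,j}/2\rfloor$. These matrices again have differences at most $\delta$ along $k$. Compute $C'=A'\star B'$ recursively. Every index is within one of an odd index, so
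\[
2C'_{i,j}-2\delta\le C_{i,j}\le 2C'_{i,j}+2 .
\]
Solve the counting problem for $H=2C'+s$ with $s=-2\delta,\dots,2$. For each pair, return the least value with a positive count.
\end{proof}

Put $\kappa=\frac14\min\{\beta,\frac12-\beta\}$ and $\beta'=\beta+2\kappa<1/2$. Let $\eps_0$ be given by Theorem~\ref{thm:sparse} for $\beta'$ and $\kappa$, decreased if necessary so that $\eps_0\le\kappa$. Set
\[
G=n^{\kappa},\qquad P=n^{(\beta+\eps_0)/2-\kappa}.
\]
Choose primes $g\in[G,2G]$ and $p\in[P,2P]$ independently and uniformly, and let $q=pg$. For large $n$ the two ranges are disjoint. A nonzero integer of size $O(n)$ has $O(1)$ prime factors in each range, so $q$ divides it with probability $\tilde O(1/(PG))$.

\subsection{Handle false matches}

Call $(i,k,j)$ a \emph{false match} if $f_{i,j}(k)$ is a nonzero multiple of $q$.

\begin{lemma}\label{lem:false}
All false matches can be listed in expected time $\tilde O(n^2+n^{2+\beta}/(PG))$.
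\end{lemma}
\begin{proof}
Fix $(i,j)$ and halve $[n_2]$ repeatedly to get a binary tree of intervals. Call an interval with length $\ell$ and first element $k_0$ \emph{suspicious} if a nonzero multiple of $q$ lies within $2\delta\ell$ of $f_{i,j}(k_0)$. This takes constant time to test. Every interval containing a false match is suspicious. So we start at the root, descend only from suspicious intervals, and test each leaf that we reach.

By a union bound, an interval of length $\ell$ is suspicious with probability $\tilde O(\ell/(PG))$. The lengths on one level sum to at most $n_2$. Hence we visit $\tilde O(1+n_2/(PG))$ intervals in expectation. Now sum over $(i,j)$.
\end{proof}

\subsection{Handle congruences}

\begin{lemma}\label{lem:cong}
The numbers $|\{k: q\mid f_{i,j}(k)\}|$ can be computed for all $(i,j)$ in time $\tilde O(PG\,n^{2-\eps_0})$.
\end{lemma}
\begin{proof}
The number for $(i,j)$ is the sum of those coefficients of
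\[
\Phi_{i,j}(t)=\sum_{k:\ g\mid f_{i,j}(k)}t^{(A_{i,k}\bmod p)+(B_{k,j}\bmod p)}
\]
whose exponents are congruent to $H_{i,j}$ modulo $p$. The degree is less than $2p$ and the coefficients lie in $[0,n]$. We evaluate all $\Phi_{i,j}$ at $t=1,\dots,2p$ modulo a prime in $(2n,4n]$, and then interpolate. Interpolation takes time $\tilde O(Pn^2)$, which is within the bound since $\eps_0\le\kappa$. It remains to handle one value of $t$ in time $\tilde O(Gn^{2-\eps_0})$. Below, $a,b,c\in\mathbb Z_g$, congruences are modulo $g$, brackets are indicators, and powers of $t$ are reduced modulo the auxiliary prime.

Suppose $n_2\le n^\beta$. Define
\[
X_{i,(k,a)}=[A_{i,k}\equiv a]\,t^{A_{i,k}\bmod p},\qquad
Y^c_{(k,a),j}=[B_{k,j}\equiv c-a]\,t^{B_{k,j}\bmod p}.
\]
Then $\Phi_{i,j}(t)=(XY^c)_{i,j}$ on $W_c=\{(i,j):H_{i,j}\equiv c\}$. The inner dimension is $n_2g\le n^{\beta'}$. The sets $W_c$ are disjoint, so they can be cut into $O(G)$ pieces in total, each of size at most $n^{2-\kappa}$. Apply Theorem~\ref{thm:sparse}(a) to each piece.

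Suppose $n_3\le n^\beta$. Define
\[
V^a_{i,k}=[A_{i,k}\equiv a]\,t^{A_{i,k}\bmod p},\qquad
Y_{k,(j,b)}=[B_{k,j}\equiv b]\,t^{B_{k,j}\bmod p}.
\]
Then $\Phi_{i,j}(t)=\sum_a(V^aY)_{i,(j,H_{i,j}-a)}$. The matrices $V^a$ have at most $n^2$ nonzero entries altogether. Cut them into $O(G)$ pieces and apply Theorem~\ref{thm:sparse}(b). The case $n_1\le n^\beta$ follows by transposing.
\end{proof}

\subsection{Correctness and Time Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Subtracting the false matches from the counts of Lemma~\ref{lem:cong} solves the counting problem, whichever primes were chosen. Since $PG=n^{(\beta+\eps_0)/2}$, Lemmas~\ref{lem:scale}--\ref{lem:cong} give expected time
\[
\tilde O\bigl(n^2+n^{2+\beta}/(PG)+PG\,n^{2-\eps_0}\bigr)=\tilde O\bigl(n^{2+\beta/2-\eps_0/2}\bigr).\qedhere
\]
\end{proof}

\section{Improved Algorithm for Sparse Products}\label{sec:sparse}

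A \emph{tensor} $T$ is a nonzero bilinear map over $\overline{\mathbb Q}$ with fixed coordinates. We also view it as a trilinear form with three \emph{legs}: the inputs $X,Y$ and the output $Z$. Let $z(T)$ be its number of outputs. The tensor $\ang m$ consists of $m$ independent scalar multiplications, and $\ang{a,b,c}$ multiplies an $a\times b$ matrix by a $b\times c$ matrix.

Let $\mathbb F=\overline{\mathbb Q}(\lambda)$. A \emph{degeneration} $S\to T$ is a triple of matrices $E_1,E_2,M$ over $\mathbb F$ such that
\[
M\,S(E_1x,E_2y)=T(x,y)+O(\lambda),
\]
where the coefficients of the error term vanish at $\lambda=0$. We call $M$ the \emph{decoder}. Tensoring degenerations tensors their decoders. Degenerations also compose, once $\lambda$ is replaced by a high power of $\lambda$ in the first one, and then the decoders multiply. This replacement changes no rank and no pattern of nonzero entries.

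\subsection{Non-rigid decoders}

All sequences below are indexed by $N\to\infty$, and $o(N)$ may have either sign.

\begin{definition}
A sequence of matrices $M_N$ over $\mathbb F$, with $z_N$ rows, is \emph{nearly square} if $M_N$ has $z_N2^{o(N)}$ columns. It is \emph{good} if, in addition, for every $\sigma>0$ there is $\eps>0$ such that for all large $N$ we can write $M_N=L+S$, where $\rank L\le z_N2^{-\eps N}$ and $S$ has at most $2^{\sigma N}$ nonzero entries per row.
\end{definition}

Let $F_m=(\zeta^{ab})_{0\le a,b<m}$, where $\zeta$ is a primitive $m$-th root of unity. We need the following weak form of the theorem of Dvir and Liu.

\begin{lemma}[\cite{DL}]\label{lem:DL}
For all $\gamma,K>0$ there are arbitrarily large $q$ such that $F_q=L+S$, where $\rank L\le q/K$ and $S$ has at most $q^\gamma$ nonzero entries per row.
\end{lemma}

The lemma is stated over $\mathbb C$. Once the support of $S$ is fixed, its conclusion is a system of polynomial equations over $\overline{\mathbb Q}$. So it holds over $\overline{\mathbb Q}$ by the Nullstellensatz.

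\begin{lemma}\label{lem:good}
The following sequences are good.
\begin{enumerate}
\item[(i)] A nearly square sequence with $2^{o(N)}$ nonzero entries per row.
\item[(ii)] The product or the Kronecker product of two good sequences.
\item[(iii)] The powers $M^{\otimes N}$ of a fixed square matrix $M$.
\item[(iv)] The matrices $F_m$ with $m=2^{hN+o(N)}$, for fixed $h\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $L=0$. For (ii), use $MM'=(LM'+SL')+SS'$ and the same identity with $\otimes$.

For (iii), let $M$ be $q\times q$. By Gaussian elimination, $M$ is a product of permutation matrices, diagonal matrices, and matrices that differ from the identity in one off-diagonal position $(a,b)$. By (i) and (ii), only the last kind needs a proof. The entry $(u,v)$ of its power is nonzero only if the word $v$ arises from $u$ by changing some letters $a$ to $b$. Call a word atypical if its number of letters $a$ differs from $N/q$ by more than $\xi N$. By Hoeffding's inequality, at most $2q^N\exp(-2\xi^2N)$ words are atypical. Put the entries in atypical rows or columns into $L$. Each row then has at most $\sum_{j\le2\xi N}\binom Nj$ nonzero entries left, which is at most $2^{\sigma N}$ for small $\xi$.

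For (iv), we may assume $h>0$ by (i). Given $\sigma$, fix $0<\gamma<\sigma/(12h)$. Apply Lemma~\ref{lem:DL} with $K=12^{1/\gamma}$, taking $q\ge6$ with $q^\gamma\ge2$. Put $q_0=\lfloor q/2\rfloor$, so that $q\le3q_0\le q_0^2$, and let $q_0^{t-1}<m\le q_0^t$. Expand $F_q^{\otimes t}=(L+S)^{\otimes t}$. The terms with at least $\gamma t$ factors $L$ have total rank at most
\[
2^tq^tK^{-\gamma t}\le(q_0/2)^t\le q_0m2^{-t}.
\]
The other terms together have at most $2^tq^{2\gamma t}\le(q_0m)^{6\gamma}$ nonzero entries per row.

Since $2ab=(a+b)^2-a^2-b^2$, scaling rows and columns turns $F_m$ into a matrix whose $(a,b)$ entry depends only on $a+b$. Regard the base-$q_0$ digit vectors of $a$ and $b$ as elements of $\mathbb Z_q^t$. Their sum in this group determines $a+b$. So the scaled matrix is a submatrix of $(\psi(u+v))_{u,v\in\mathbb Z_q^t}$ for some function $\psi$. By Fourier inversion, the latter equals $F_q^{\otimes t}\Delta F_q^{\otimes t}$ with $\Delta$ diagonal. Hence $F_m$ is a matrix of rank at most $2q_0m2^{-t}$ plus a matrix with at most $(q_0m)^{12\gamma}$ nonzero entries per row. As $q_0$ is fixed and $t=\Theta(N)$, this proves (iv).
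\end{proof}

\subsection{Conversions that preserve the outputs}

A \emph{stock} is a formal finite sum $U=\sum_Ta_TT$ of tensors with real coefficients $a_T\ge0$. It stands for the sequence $U_N=\bigotimes_TT^{\otimes\lfloor a_TN\rfloor}$. The empty stock $0$ stands for $\ang1$.

\begin{definition}
We write $U\Rightarrow V$ if there are degenerations $\ang{m_N}\otimes U_N\to\ang{m'_N}\otimes V_N$ whose decoders form a good sequence, where $m_N=2^{hN+o(N)}$ and $m'_N=2^{h'N+o(N)}$ for some fixed $h,h'\ge0$.
\end{definition}

Rounding does not affect this relation. We can remove $o(N)$ tensor factors by keeping one nonzero term of each, and we can create them from $2^{o(N)}$ scalar multiplications. In both cases the decoders are good by Lemma~\ref{lem:good}(i). Together with Lemma~\ref{lem:good}(ii), this shows that $\Rightarrow$ is transitive and that conversions can be added. Replacing $N$ by $\lfloor cN\rfloor$ shows that they can be scaled by any $c>0$. Also $S\otimes T\Leftrightarrow S+T$ and $\ang m\Leftrightarrow0$. By Lemma~\ref{lem:good}(iii),
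\begin{equation}\label{eq:same}
\text{if $S\to T$ and $z(S)=z(T)$, then $S\Rightarrow T$.}
\end{equation}

For $\{i,j,k\}=\{X,Y,Z\}$, the \emph{convolution} $\PP_{ij}(r,s)$ is the form $\sum_{0\le a<r,\,0\le b<s}u_av_bw_{a+b}$, with $u,v,w$ on the legs $i,j,k$. Thus $\PP_{XY}(r,s)$ is polynomial multiplication and has $r+s-1$ outputs, while $\PP_{XZ}(r,t)$ has $t$ outputs. Put $\DD_i(m)=\PP_{ij}(1,m)$. Then $\DD_Z(m)$ is an inner product, and
\[
\ang{a,b,c}=\DD_Y(a)\otimes\DD_Z(b)\otimes\DD_X(c).
\]
We abbreviate $\bx=\DD_X(2)$, $\by=\DD_Y(2)$, $\bz=\DD_Z(2)$ and $\bo=\bx+\by$. If $m'=m2^{o(N)}$, then $\DD_i(m')$ can be assembled from $\lceil m'/m\rceil$ copies of $\DD_i(m)$, with decoders as in Lemma~\ref{lem:good}(i). In particular $\DD_i(m)\Leftrightarrow(\log m)\DD_i(2)$ for fixed $m$.

A sum $T=\sum_hT_h$ consists of \emph{sectors sharing leg $i$} if the variables on each of the other two legs are partitioned among the $T_h$.

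\begin{lemma}[\cite{OpenAI}; {\cite[Section 2]{Uzn}}]\label{lem:split}
Let $\{i,j,k\}=\{X,Y,Z\}$ and $r\ge1$.
\begin{enumerate}
\item[(a)] For $s\ge2$, the tensor $\PP_{ij}(r,s)\otimes\DD_i(2)$ degenerates to two sectors sharing leg $i$, isomorphic to $\PP_{ij}(r,s+1)$ and $\PP_{ij}(r,s-1)$.
\item[(b)] For $s\ge1$, the tensor $\PP_{ij}(r,3s+r-1)$ degenerates to three sectors sharing leg $i$. Two are isomorphic to $\PP_{ij}(r,s)$ and one to $\PP_{ik}(r,s)$.
\end{enumerate}
\end{lemma}

The legs $i,j,k$ have dimensions $r,\ 2s,\ 2(r+s-1)$ on both sides of (a), and $r,\ 3s+r-1,\ 3s+2r-2$ on both sides of (b). So~\eqref{eq:same} applies whichever leg is the output. The construction in the next proof is also from~\cite{OpenAI,Uzn}. We repeat it because we need its decoder.

\begin{lemma}\label{lem:sep}
Let $T=\sum_hT_h$ consist of sectors sharing leg $i$. If $i\ne Z$, let $\pi_h=z(T_h)/z(T)$. If $i=Z$, let $\pi$ be any probability distribution on the sectors. Then
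\[
T\Rightarrow\sum_h\pi_hT_h+\mathrm H(\pi)\,\DD_i(2),
\]
where $\mathrm H$ is the Shannon entropy.
\end{lemma}
\begin{proof}
The sectors of $T^{\otimes N}$ are indexed by words. Keep those in which each letter $h$ occurs $N_h$ times, for a fixed choice of $N_h=\pi_hN+O(1)$ with sum $N$. This leaves a tensor $T'=\sum_{w=1}^mT'_w$ with $m=2^{\mathrm H(\pi)N+o(N)}$. If $i=Z$, we keep all outputs. Otherwise we keep $m\prod_hz(T_h)^{N_h}=z(T)^N2^{o(N)}$ outputs, by the choice of $\pi$. So the decoder of this step is good.

Write $\mathsf a_a$ for the variables of $T'$ on leg $i$, and $\mathsf b_{wb},\mathsf c_{wc}$ for those on the other legs. Let $\zeta$ be a primitive $2m$-th root of unity. Take $2m$ copies of $T'$, and in copy $\ell$ substitute
\[
\mathsf a_a\mapsto\sum_{g=1}^m\zeta^{\ell g}\lambda^{g^2}\mathsf a_{ag},\qquad
\mathsf b_{wb}\mapsto\sum_{u=1}^m\zeta^{\ell(u-w)}\lambda^{2wu-w^2}\mathsf b_{wbu},\qquad
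\mathsf c_{wc}\mapsto\frac1{2m}\sum_{v=1}^m\zeta^{-\ell v}\lambda^{-2wv}\mathsf c_{wcv}.
\]
The sum over $\ell$ keeps exactly the terms with $g+u=w+v$. Such a term carries $\lambda^{(g-w)^2}$, so at $\lambda=0$ only the terms with $g=w$ and $u=v$ remain. We have obtained
\[
\ang{2m}\otimes T'\to\bigoplus_wT'_w\otimes\DD_i(m).
\]
Whichever leg is the output, the decoder has $m\,z(T')$ rows and $2m\,z(T')$ columns, and each row is a multiple of a row of $F_{2m}\otimes I$. It is good by Lemma~\ref{lem:good}. Finally, a permutation of coordinates identifies the result with $\ang m\otimes\DD_i(m)\otimes\bigotimes_hT_h^{\otimes N_h}$.
\end{proof}

We will use some convolutions as catalysts. They can be created and discarded at the price of enlarging the outer dimensions.

\begin{lemma}\label{lem:catalyst}
We have $0\Rightarrow\PP_{XY}(r,s)$, and in particular $0\Rightarrow\bx$ and $0\Rightarrow\by$. For every stock $U$ of convolutions there is $c\ge0$ with $U\Rightarrow c\,\bo$ and $0\Rightarrow U+c\,\bo$.
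\end{lemma}
\begin{proof}
Evaluation and interpolation give $\ang{r+s-1}\to\PP_{XY}(r,s)$, so the first claim follows from~\eqref{eq:same}. Hence we may always add multiples of $\bx$ and $\by$ to the right side of a conversion. For the other claims it suffices to treat a single convolution.

\emph{Discarding.} Setting inputs to zero turns $\PP_{XZ}(r,t)$ into $\DD_X(t)$ and keeps all outputs. The case of $\PP_{YZ}$ is symmetric. In $\PP_{XY}(r,s)$ with $s\ge2$, multiply $x_a$ by $\lambda^{-a}$ and output number $k$ by $\lambda^{\min\{k,r-1\}}$. In the limit the outputs are
\[
x_0y_0,\ \dots,\ x_{r-1}y_0\quad\text{and}\quad x_{r-1}y_1,\ \dots,\ x_{r-1}y_{s-1}.
\]
These are sectors $\DD_Y(r)$ and $\DD_X(s-1)$ sharing leg $X$, and Lemma~\ref{lem:sep} applies. For $s=1$ the tensor is already $\DD_Y(r)$.

\emph{Creating.} Lemma~\ref{lem:split}(b) splits $\PP_{XY}(2,4)$ into sectors $\by,\by,\bz$ sharing leg $X$. By Lemma~\ref{lem:sep} and scaling, $0\Rightarrow\bz+c\,\bo$ for some $c$. Each of $\PP_{XZ}(r,t)$ and $\PP_{YZ}(r,t)$ consists of $t$ inner products of length $r$. So it arises from $\ang t\otimes\DD_Z(r)$ with the identity as decoder.
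\end{proof}

\subsection{Reach every exponent below one half}

Our aim is $0\Rightarrow\bo+\beta\bz$. Let $\mathcal V$ be the real vector space with the convolutions as a basis. A linear functional $\varphi$ on $\mathcal V$ is \emph{monotone} if $\varphi(U)\ge\varphi(V)$ whenever $U\Rightarrow V$. It is \emph{symmetric} if exchanging the legs $X$ and $Y$ leaves it unchanged.

\begin{lemma}\label{lem:four}
If $\varphi$ is monotone and symmetric and $\varphi(\bx)=\varphi(\by)=-1$, then $\varphi(\bz)\le4$.
\end{lemma}
\begin{proof}
Let $w=\varphi(\bz)$ and assume $w>0$. Extend $\varphi$ additively to tensor products of convolutions, and put $\Psi(T)=z(T)\bigl(\varphi(T)+\log z(T)\bigr)$. Suppose Lemma~\ref{lem:split} splits $T$ into sectors $T_h$. If they share $X$, then~\eqref{eq:same} and Lemma~\ref{lem:sep} give $\varphi(T)\ge\sum_h\pi_h\varphi(T_h)-\mathrm H(\pi)$, which says
\[
\Psi(T)\ge\sum_h\Psi(T_h).
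\]
If they share $Z$, then $\varphi(T)\ge\sum_h\pi_h\varphi(T_h)+w\mathrm H(\pi)$ for every $\pi$. Taking $\pi_h$ proportional to $2^{\varphi(T_h)/w}$ gives
\[
2^{\varphi(T)/w}\ge\sum_h2^{\varphi(T_h)/w}.
\]
Define
\[
a(r,s)=\Psi(\PP_{XY}(r,s)),\qquad b(r,t)=\Psi(\PP_{XZ}(r,t)),\qquad h(r,t)=2^{\varphi(\PP_{XZ}(r,t))/w}.
\]
Tensoring with $\bx$ doubles $\Psi$, and tensoring with $\bz$ doubles $2^{\varphi/w}$. So Lemma~\ref{lem:split}(a) shows that the sequences $a(r,\cdot)$, $b(r,\cdot)$ and $h(\cdot,t)$ are concave. Lemma~\ref{lem:split}(b) and symmetry give
\begin{align}
a(r,3s+r-1)&\ge2a(r,s)+b(r,s),\label{eq:t1}\\
b(r,3s+r-1)&\ge2b(r,s)+a(r,s),\label{eq:t2}\\
h(3r+t-1,t)&\ge3h(r,t).\label{eq:t3}
\end{align}

We use one elementary fact twice. Let $f$ be concave on the positive integers, with $f(3s+2c)\ge3f(s)$ for all $s$, where $2c$ is a nonnegative integer. The map $s\mapsto3s+2c$ triples $s+c$, so $f(s)/(s+c)$ does not decrease along its orbits. Hence the limiting slope $\Lambda$ of $f$ is finite, and
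\begin{equation}\label{eq:slope}
f(s+1)-f(s)\ge\Lambda\ge f(s)/(s+c).
\end{equation}

First apply~\eqref{eq:slope} to $h(\cdot,2r)$, using~\eqref{eq:t3}. This gives
\begin{equation}\label{eq:h}
\frac{h(r+1,2r)}{h(r,2r)}\ge\frac{4r+1}{4r-1}\ge\sqrt{\frac{r+1}{r}}.
\end{equation}

Next apply it to $a(r,\cdot)+b(r,\cdot)$ with $c=(r-1)/2$. Both summands are concave, so both have finite limiting slopes. By~\eqref{eq:t1} and~\eqref{eq:t2}, each slope is at least the other. Call their common value $\Lambda_r$. Then $a(r,s)+b(r,s)\le(2s+r-1)\Lambda_r$. Since $a(r,s)-s\Lambda_r$ and $b(r,t)-t\Lambda_r$ are nondecreasing in $s$ and $t$, it follows that
\begin{equation}\label{eq:ab}
a(r,s)+b(r,t)\le(s+t+r-1)\Lambda_r\qquad\text{for all }s,t\ge1.
\end{equation}

Now define
\[
\Gamma(r,s)=\frac{a(r,s)+b(r,r+s-1)}{r+s-1}.
\]
By~\eqref{eq:ab}, $\Gamma(r,s)\le2\Lambda_r$. Increasing $s$ by one adds at least $2\Lambda_r$ to the numerator and one to the denominator. Hence $\Gamma(r,s+1)\ge\Gamma(r,s)$. By symmetry $a(r+1,r)=a(r,r+1)$, so~\eqref{eq:h} gives
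\[
\Gamma(r+1,r+1)\ge\Gamma(r+1,r)\ge\Gamma(r,r+1)+\frac w2\log\frac{r+1}r\ge\Gamma(r,r)+\frac w2\log\frac{r+1}r .
\]
As $\Gamma(1,1)=0$, we get $\Lambda_r\ge\frac12\Gamma(r,r)\ge\frac w4\log r$. Using symmetry once more,
\[
a(r+1,r+1)\ge a(r,r)+\Lambda_r+\Lambda_{r+1}\ge a(r,r)+\frac w2\log r .
\]
Since $a(1,1)=0$, this yields $a(r+1,r+1)\ge\frac w2\log r!$. On the other hand, $\varphi(\PP_{XY}(r+1,r+1))\le0$ by Lemma~\ref{lem:catalyst}, so $a(r+1,r+1)\le(2r+1)\log(2r+1)$. Letting $r\to\infty$ gives $w\le4$.
\end{proof}

\begin{lemma}\label{lem:half}
For every $0<\beta<1/2$ we have $0\Rightarrow\bo+\beta\bz$.
\end{lemma}
\begin{proof}
Let $\mathcal C\subseteq\mathcal V$ consist of the differences $V-U$ of stocks of convolutions with $U\Rightarrow V$. This is a convex cone containing $\bo$. Put
\[
\mu(v)=\inf\{c\in\mathbb R: v+c\,\bo\in\mathcal C\}.
\]
The function $\mu$ is subadditive and positively homogeneous, and $\mu<+\infty$ by Lemma~\ref{lem:catalyst}.

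Suppose $\mu(\bz)>2$. Then $\mu$ is finite everywhere, because $\mu(\bz)\le\mu(v)+\mu(\bz-v)$. The Hahn--Banach theorem gives a linear functional $\varphi\le\mu$ with $\varphi(\bz)=\mu(\bz)$. It is monotone, since $\mu\le0$ on $\mathcal C$. Also $\varphi(\bo)=-1$, since $\mu(\bo)\le-1$ and $\mu(-\bo)\le1$. Exchanging $X$ and $Y$ preserves $\Rightarrow$. So the sum of $\varphi$ and its mirror image is monotone and symmetric. It has value $-1$ on $\bx$ and $\by$, and value greater than $4$ on $\bz$. This contradicts Lemma~\ref{lem:four}.

Thus $\mu(\bz)\le2$. Choose $2<c<1/\beta$. There is a stock $U$ of convolutions with $U\Rightarrow U+\bz+c\,\bo$. Create $U$ by Lemma~\ref{lem:catalyst}, use this conversion $t$ times, and discard $U$. We get $0\Rightarrow t\bz+(ct+c')\bo$, with $c'$ independent of $t$. Fix $t$ with $ct+c'\le t/\beta$, raise the coefficient of $\bo$ to $t/\beta$, and scale.
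\end{proof}

\begin{corollary}\label{cor:decoder}
For all $0<\beta<1/2$ and $\sigma>0$ there are $\eps>0$ and a sequence of degenerations $\ang R\to\ang{e,d,e}$ with $e\to\infty$, $d\ge e^\beta$ and $R=e^{2+o(1)}$, whose decoders have the form $L+S$, where $\rank L\le e^{2-\eps}$ and $S$ has at most $e^\sigma$ nonzero entries per row.
\end{corollary}
\begin{proof}
Fix $\beta<\beta'<1/2$ and let $T=\ang{2^N,2^{\lfloor\beta'N\rfloor},2^N}$. Lemma~\ref{lem:half} gives $\ang{m_0}\to\ang m\otimes T$ with good decoders, where $m=2^{hN+o(N)}$. The decoders are nearly square, so $k=\lceil m_0/m\rceil=2^{2N+o(N)}$. Tensoring with $\ang m$ and dropping spare products gives $\ang{km^2}\to\ang{m^2}\otimes T$.

As in~\cite{Sch}, we reuse the factor $\ang{m^2}$. After $t$ rounds, and a last step with the identity as decoder,
\[
\ang{k^tm^2}\to\ang{m^2}\otimes T^{\otimes t}\to\ang{m,1,m}\otimes T^{\otimes t}.
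\]
For fixed $t$ the decoders are good. The result has $e=m2^{tN}$ and $d=2^{t\lfloor\beta'N\rfloor}$. Choose $t$ with $\beta't>\beta(t+h)$.
\end{proof}

\subsection{Handle the low-rank part}

In a degeneration from $\ang R$, we say that an output \emph{uses} one of the $R$ products if the corresponding entry of the decoder is nonzero.

\begin{lemma}\label{lem:identity}
For all $0<\beta<1/2$ and $\sigma>0$ there is $0<\eps\le1$ such that the following holds for every $\eta>0$. There is a degeneration $\ang R\to\ang{e,d,e}$ with $e^\beta\le d\le e^{1/2}$, whose products are labelled \emph{heavy} or \emph{light}, such that, with $Q=e^2$,
\begin{enumerate}
\item[(i)] $Q^\eta\ge2$ and $R\le Q^{1+\eta}$;
\item[(ii)] at most $Q^{1-\eps}$ products are heavy;
\item[(iii)] every output uses at most $Q^\sigma$ light products.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\beta<\beta'<1/2$ and an integer $t$ with $\beta't>\beta(t+4)$. Apply Corollary~\ref{cor:decoder} to $\beta'$ and $\sigma$. It gives $\eps_1>0$ and degenerations $\ang{R_0}\to\ang{e_0,d_0,e_0}$ with decoders $M=L+S$. Put $f=R_0^2=e_0^{4+o(1)}$. Take the $t$-th tensor power and tensor it with the outer product $\ang{f,1,f}$. This is a degeneration to $\ang{e,d_0^t,e}$ with $e=e_0^tf$. Its outputs are the entries of the $f\times f$ matrices
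\[
\sum_{\rho\in[R_0]^t}(M^{\otimes t})_{s,\rho}\;u_\rho v_\rho^{\mathsf T},\qquad s\in[e_0^2]^t,
\]
where $u_\rho$ and $v_\rho$ are vectors of $f$ linear forms in the first and second input. We compute exactly the same forms over $\mathbb F$ in another way, using
\[
M^{\otimes t}=S^{\otimes t}+\sum_{j=1}^tS^{\otimes(j-1)}\otimes L\otimes M^{\otimes(t-j)}.
\]

For the first term, take the entries of all $u_\rho v_\rho^{\mathsf T}$ as light products. There are $R_0^tf^2=Q^{1+o(1)}$ of them, and each output uses at most $e_0^{\sigma t}\le Q^\sigma$.

For the $j$-th term of the sum, write $L=L'L''$, where $L''$ has at most $e_0^{2-\eps_1}$ rows. For every row $a$ of $L''$ and every choice of the letters of $\rho$ other than $\rho_j$, compute
\[
\sum_{\rho_j=1}^{R_0}L''_{a,\rho_j}\,u_\rho v_\rho^{\mathsf T}.
\]
The $j$-th term consists of linear combinations of these matrices. Each is a product of shape $f\times\sqrt f\times f$, and such a product has rank $f^{2+o(1)}$ because $\omega(1,1/2,1)=2$~\cite{Uzn}. Call all multiplications made here heavy. Their number is at most
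\[
t\,R_0^{t-1}e_0^{2-\eps_1}f^{2+o(1)}=Q^{1-\eps_1/(2t+8)+o(1)}.
\]

Set $\eps=\min\{1,\eps_1/(4t+16)\}$. Given $\eta$, take $e_0$ large enough for (i) and (ii), and for $d_0^t\ge e^\beta$ and $\lceil e^\beta\rceil\le e^{1/2}$. Finally set inputs to zero so that the inner dimension becomes $d=\lceil e^\beta\rceil$.
\end{proof}

\subsection{Correctness and Time Analysis}

It remains to apply one fixed identity recursively and to skip unused work, as in~\cite{AV}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Apply Lemma~\ref{lem:identity} with $\sigma=\kappa/8$ to get $\eps$. Put $\gamma=\eps\sigma$ and $\eta=\gamma/16$, and fix the resulting degeneration $(E_1,E_2,M)$. Its size does not depend on $n$. Let $k=\lceil\log_en\rceil$ and pad the input to shape $e^k\times d^k\times e^k$. Then $Q^k=O(n^2)$ and $|W|\le Q^{(1-4\sigma)k}$.

Index the entries of $X$ and $Y$ by $[ed]^k$, and those of $XY$ by $[Q]^k$. For a word $\rho\in[R]^j$, define vectors $x^\rho,y^\rho$ indexed by $[ed]^{k-j}$, starting from $x^\emptyset=X$ and $y^\emptyset=Y$:
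\[
x^{\rho r}=\sum_a(E_1)_{r,a}\,x^\rho(a,\cdot),\qquad y^{\rho r}=\sum_a(E_2)_{r,a}\,y^\rho(a,\cdot).
\]
Define vectors $v^\rho$ indexed by $[Q]^{k-j}$ in the opposite direction. Put $v^\rho=x^\rho y^\rho$ if $j=k$, and otherwise
\[
v^\rho(c,s)=\sum_rM_{c,r}\,v^{\rho r}(s).
\]
This is the $k$-th tensor power of the degeneration, so $v^\emptyset=XY+O(\lambda)$.

\emph{Needed values.} Call the pairs $(\emptyset,s)$ with $s\in W$ \emph{needed}. If $(\rho,cs)$ is needed and $M_{c,r}\ne0$, call $(\rho r,s)$ needed. We bound the number of needed pairs on level $j$, that is, with $|\rho|=j$.

Consider first the pairs whose word $\rho$ has at most $\sigma k$ heavy letters. Each is determined by an element of $W$, the positions of the heavy letters, the heavy letters, and the light letters. By (iii), each light letter has at most $Q^\sigma$ choices. So these pairs number at most
\[
|W|\cdot2^k\cdot Q^{\sigma k}\cdot Q^{\sigma k}\le Q^{(1-2\sigma+\eta)k}.
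\]
By (i) and (ii), the pairs with more than $\sigma k$ heavy letters, needed or not, number at most
\[
2^kQ^{(1+\eta)k-\eps\sigma k}\le Q^{(1-\gamma+2\eta)k}.
\]
Each level therefore has at most $2Q^{(1-7\gamma/8)k}$ needed pairs. We list them level by level, removing duplicates by sorting. We compute $v^\rho(s)$ only for needed pairs, with $O(1)$ operations each.

\emph{Encoding.} We compute $x^\rho$ and $y^\rho$ for every word $\rho$ that occurs in a needed pair. These words are closed under taking prefixes, and each entry costs $O(1)$ operations. A vector on level $j$ has $(ed)^{k-j}\le Q^{3(k-j)/4}$ entries. If $k-j\le\gamma k/2$, the bound on needed pairs shows that level $j$ costs $O(Q^{(1-\gamma/2)k})$. Otherwise we use that there are at most $R^j$ words. The level then costs
\[
O\bigl(Q^{(1+\eta)j+3(k-j)/4}\bigr)\le O\bigl(Q^{(1+\eta-\gamma/8)k}\bigr)=O\bigl(Q^{(1-\gamma/16)k}\bigr).
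\]
In total we perform $\tilde O(n^{2-\gamma/8})$ operations.

\emph{Arithmetic.} The finitely many entries of $E_1,E_2,M$ are rational functions over a fixed number field, with ring of integers $\mathcal O$. Multiply the three matrices by a common denominator $\Delta\in\mathcal O[\lambda]$. Every intermediate value is then a polynomial of degree $O(\log n)$, whose coefficients have $O(\log n)$-bit coordinates in a fixed integral basis. So an operation takes polylogarithmic time. The final values are $\Delta^{3k}\bigl((XY)_{i,j}+O(\lambda)\bigr)$. Comparing with the lowest nonzero term of $\Delta^{3k}$ recovers $(XY)_{i,j}$. This proves (a), with any saving smaller than $\gamma/8$.

For (b), let $W$ be the support of $V$, and fix $Y^{\mathsf T}$ as the second factor. The computation above is then an explicit linear circuit over $\mathcal O[\lambda]$ of size $\tilde O(n^{2-\gamma/8})$ and depth $O(k)$. Up to the factor $\Delta^{3k}$ and an error $O(\lambda)$, it maps $X$ to the entries of $XY^{\mathsf T}$ in $W$. Reversing all its edges gives a circuit of the same size and depth for the transposed linear map, which is $V\mapsto VY$. The same bounds on arithmetic apply.
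\end{proof}

\end{document}
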